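\documentclass[reqno, a4paper, 11pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[hmargin=2.75cm, vmargin=2.75cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\mr}{\mathbb{R}}
\newcommand{\ms}{\mathbb{S}}
\newcommand{\mch}{\mathcal{H}}
\newcommand{\mcl}{\mathcal{L}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\hg}{\hat{g}}
\newcommand{\tg}{\tilde{g}}
\newcommand{\bh}{\bar{h}}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\jx}{\langle x \rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}
\title[The Hebey--Vaugon conjecture]{The Hebey--Vaugon conjecture\\
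and the equivariant Yamabe problem\\
for metrics of Sobolev class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n \ge 3$ and $G$ a group of isometries having an orbit of $k$ points.
We prove that the $G$-equivariant Yamabe constant is strictly less than $k^{2/n}$ times the Yamabe constant of the sphere,
unless $k=1$ and $M$ is conformal to the sphere.
This was conjectured by Hebey and Vaugon in 1993 and was known for $n \le 37$.
The proof applies to all metrics of class $W^{1,q}$ with $q>n$, and so it also solves the Yamabe problem for these metrics in every dimension.
As further consequences, we solve the equivariant Yamabe problem with minimal boundary
and obtain invariant conformal metrics with prescribed scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}
The purpose of this paper is to prove the Hebey--Vaugon conjecture in all dimensions.
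The conjecture is the equivariant form of the strict inequality of Aubin and Schoen, on which the solution of the Yamabe problem rests.

\medskip
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n \ge 3$ with scalar curvature $R_g$, and let $G$ be a group of isometries.
We write $H^1_G(M)$ for the space of $G$-invariant functions in $H^1(M)$ and set
\[E_g(u) = \int_M \left( a |\nabla u|_g^2 + R_g u^2 \right) dv_g, \qquad a := \frac{4(n-1)}{n-2}, \qquad 2^* := \frac{2n}{n-2}.\]
The {\it equivariant Yamabe constant} is
\[Y_G(M,g) = \inf_{u \in H^1_G(M) \setminus \{0\}} \frac{E_g(u)}{\|u\|_{L^{2^*}(M)}^2}.\]
If a positive function $u$ attains it, then $u^{4/(n-2)}g$ is a $G$-invariant metric of constant scalar curvature.
For the trivial group we get the Yamabe constant $Y(M,g)$, whose value on the unit sphere $\ms^n$ is $Y_n := n(n-1)|\ms^n|^{2/n}$.
Passing to the closure of $G$ changes neither the invariant functions nor the finite orbits, so we may take $G$ to be a compact Lie group.

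By the work of Yamabe \cite{Ya}, Trudinger \cite{Tr}, Aubin \cite{Au} and Schoen \cite{Sc}, the constant $Y(M,g)$ is always attained.
The decisive step is that $Y(M,g)<Y_n$ unless $M$ is conformal to $\ms^n$.
An invariant function can concentrate only along a whole orbit.
Accordingly, Hebey and Vaugon \cite{HV} showed that $Y_G(M,g)$ is attained if
\begin{equation}\label{eq-HV}
Y_G(M,g) < Y_n \inf_{x \in M} \left(\# Gx\right)^{2/n},
\end{equation}
where $\# Gx \in \mathbb{N} \cup \{\infty\}$ is the cardinality of the orbit of $x$, and that the non-strict inequality always holds.
The {\it Hebey--Vaugon conjecture} reads:

\medskip
If $(M,g)$ is not conformal to $\ms^n$, or if $G$ has no fixed point, then \eqref{eq-HV} holds.

\medskip \noindent
Without symmetry, and if $n \ge 6$ and $M$ is not locally conformally flat, one concentrates a test function at a point where the Weyl tensor is nonzero.
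In \eqref{eq-HV} the point is dictated by the group, and the Weyl tensor may vanish there to any order $\omega$.
The next theorem collects the main known cases. Like Schoen's theorem, it relies on the positive mass theorem.

\begin{thmx}[Hebey, Vaugon \cite{HV}; Madani \cite{Md1, Md2}]\label{thm-old}
The conjecture is true under each of the following conditions:
\begin{enumerate}
\item[(a)] $G$ acts freely;
\item[(b)] $n \le 37$;
\item[(c)] $\omega \le 15$ or $\omega > \frac{n-6}{2}$ at a point whose orbit has the least cardinality.
\end{enumerate}
\end{thmx}
\noindent Hebey and Vaugon had $n \le 11$ in (b) and $\omega \le 2$ in (c), and the larger ranges are due to Madani.
A recent account of the conjecture and of its CR analogue is given in \cite[Section 1.2]{LST}.
Our first main theorem removes all the restrictions.

\begin{thm}\label{thm-HV}
The Hebey--Vaugon conjecture is true for every smooth closed connected Riemannian manifold of dimension $n \ge 3$ and every group of isometries.
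\end{thm}

We will not use the Weyl tensor or any Taylor expansion of $g$, and one weak derivative of the metric turns out to be enough.
If $g \in W^{1,q}$ with $q>n$, then $R_g$ is a distribution and $E_g$ is still a bounded quadratic form on $H^1(M)$; see Subsection \ref{subsec-energy}.
We call $(M,g)$ {\it conformally round} if there is a positive $u \in W^{1,q}(M)$ such that $(M,u^{4/(n-2)}g)$ is isometric to $\ms^n$ as a metric space.

\begin{thm}\label{thm-rough}
Let $M$ be a closed connected manifold of dimension $n \ge 3$, $g$ a metric of class $W^{1,q}$ with $q>n$,
and $G$ a compact Lie group which acts smoothly on $M$ and preserves $g$.
\begin{enumerate}
\item[(1)] If $G$ has an orbit of $k<\infty$ points, then $Y_G(M,g) < k^{2/n} Y_n$, unless $k=1$ and $(M,g)$ is conformally round.
\item[(2)] In every case, $Y_G(M,g)$ is attained by a positive function $u \in W^{1,q}(M)$.
The $G$-invariant metric $u^{4/(n-2)}g$ has constant scalar curvature in the sense of distributions.
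\end{enumerate}
\end{thm}
\begin{rmk}
(1) The exception in (1) is necessary, since $Y_G(\ms^n) = Y_n$ for every $G \subset O(n+1)$.

\medskip \noindent (2) The theorem covers all Lipschitz metrics and all metrics of class $W^{2,s}$ with $s>\frac n2$.
To our knowledge, it is new even for the trivial group.
For non-smooth metrics, existence under the {\it assumption} of a strict inequality was studied in \cite{ACM, Zh}.
Avalos, Cogo and Royo Abrego \cite{ACR} solved the Yamabe problem for $n=3$ and $g \in W^{2,s}$ with $s>3$.
\end{rmk}

The same proof deals with a prescribed function. For a continuous $G$-invariant function $f$ which is positive somewhere, let
\begin{equation}\label{eq-thr}
\Theta^*_G(f) = Y_n \inf \left\{ (\# Gx)^{2/n} f(x)^{-\frac{n-2}{n}} : x \in M,\ f(x)>0 \right\}.
\end{equation}

\begin{thm}\label{thm-ps}
Let $M$, $g$ and $G$ be as in Theorem \ref{thm-rough}, with $Y(M,g)>0$, and let $f$ be as above.
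Assume that the infimum in \eqref{eq-thr} is attained at a point $p$ with finite orbit, and that
\begin{equation}\label{eq-flat}
f(x) = f(p) + o\left(d_g(x,p)^{n-2}\right) \quad \text{as } x \to p.
\end{equation}
If $(M,g)$ is not conformally round, or if $p$ is not fixed by $G$, then $f$ is the scalar curvature of a $G$-invariant metric conformal to $g$.
This metric is smooth if $g$ and $f$ are smooth.
\end{thm}
\noindent Condition \eqref{eq-flat} is the one under which Escobar and Schoen \cite{ES} treated locally conformally flat manifolds.

\medskip
The double of a manifold with boundary has a Lipschitz metric and one more symmetry.
Hence Theorem \ref{thm-rough} also settles the equivariant problem with minimal boundary, which was studied by Ho and Shin \cite{HS}.
In this setting we define $Y_G(M,\pa M,g)$ by adding $2\int_{\pa M} H_g u^2$ to $E_g(u)$,
where $H_g$ is the sum of the principal curvatures, positive for a Euclidean ball.

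\begin{thm}\label{thm-bdry}
Let $(M,g)$ be a smooth compact connected manifold of dimension $n \ge 3$ with nonempty boundary, and $G$ a group of isometries.
Suppose that $G$ has an orbit $O$ of $k<\infty$ points. Then
\[Y_G(M,\pa M,g) < \begin{cases}
k^{2/n}\, Y_n &\text{if } O \subset M \setminus \pa M,\\
(k/2)^{2/n}\, Y_n &\text{if } O \subset \pa M,
\end{cases}\]
unless $O$ is a single boundary point and $M$ is conformal to a hemisphere.
Moreover, for every $G$, the constant $Y_G(M,\pa M,g)$ is attained by a smooth $G$-invariant conformal metric with constant scalar curvature and minimal boundary.
\end{thm}
\noindent For the trivial group, this is the result of Escobar \cite{Es} and Brendle and Chen \cite{BC} combined with the positive mass theorem.

\medskip
Our starting point is the scheme which Kim \cite{Ki} used for the prescribed fractional scalar curvature problem.
A constrained minimization reduces existence to a strict inequality.
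The inequality is tested on a bubble plus a correction that is linear in the perturbation of the metric, as in Marques \cite{Ma} and Almaraz \cite{Al},
and a mass takes over when the local terms vanish.
For the Yamabe functional, Brendle \cite{Br} discovered that the right correction is generated by a vector field,
and that the resulting quadratic term has a sign in every dimension.
His construction, made for the Yamabe flow, is the closest earlier work to ours, and Lemma \ref{lemma-corr} below is a version of his idea.
For smooth metrics, we expect that his test functions can be made invariant, and would then give another proof of Theorems \ref{thm-HV} and \ref{thm-ps}.
They are built from the Taylor polynomial of $g$ of degree $\lfloor \frac{n-2}{2} \rfloor$, which is not available in Theorem \ref{thm-rough}.

We replace the Taylor expansion by the following argument.
Send the orbit to infinity, and write the metric there, up to a conformal factor, as $e^h$ with $\tr h = 0$ and $\dv e^{-h} = 0$.
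At first $h$ decays too slowly for a mass to be defined.
If the strict inequality fails, the corrected bubble of scale $\la$ shows that $h$ is nearly a Lie derivative at that scale.
At suitable scales, which are selected by $h$ itself, this conflicts with the condition on the divergence unless $h$ has size $O(\la^{1-n/2})$.
It follows that $\nabla h \in L^2$, which is exactly what is needed to define the mass.
A second test function shows that the mass is not positive, and the positive mass theorem finishes the proof.

\medskip
Section \ref{sec-pre} contains background material and the choice of coordinates.
The existence criterion is proved in Section \ref{sec-cri} and the strict inequality in Section \ref{sec-str}.
In Section \ref{sec-ex} we deduce the four theorems. Appendix \ref{sec-reg} records the regularity results that we use.

\medskip \noindent \textbf{Notations.}

\medskip \noindent - We put $\theta = \frac{n-2}{n} = \frac{2}{2^*}$, $t_+ = \max\{t,0\}$, $\jx = (1+|x|^2)^{1/2}$ and $B_r = \{x \in \mr^n : |x|<r\}$. Repeated indices are summed.

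\medskip \noindent - $\delta$ is the Euclidean metric. The symbols $\pa$ and $\dv$, with no metric attached, are Euclidean.

\medskip \noindent - If $b$ is a metric and $h$ a field of $b$-symmetric endomorphisms, then $be^h$ is the metric $b(e^h \cdot,\cdot)$. We write $e^h$ for $\delta e^h$.
A {\it trace-free field} is such an $h$ with $\tr h = 0$.

\medskip \noindent - $\chi$ is a smooth radial function with $0 \le \chi \le 1$, $\chi = 0$ on $B_1$ and $\chi = 1$ outside $B_2$. Also, $\chi_R = \chi(\cdot/R)$.

\medskip \noindent - The letters $C$ and $c$ stand for positive constants, which never depend on the scale $\la$.

\section{Preliminaries}\label{sec-pre}
In Sections \ref{sec-pre}--\ref{sec-str}, $M$, $g$ and $G$ are as in Theorem \ref{thm-rough}. We may assume that $q<\infty$.

\subsection{The energy and the positive mass theorem}\label{subsec-energy}
In coordinates we have $R_g \sqrt{\det g} = -\pa_i P^i + Q$, where $P$ is linear and $Q$ is quadratic in $\pa g$, with coefficients that are smooth functions of $g$.
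Thus $P \in L^q$, $Q \in L^{q/2}$, and
\[\langle R_g, z \rangle = \int (P^i \pa_i z + Qz)\, dx\]
defines the scalar curvature as a distribution; see \cite{LL}. The Ricci tensor is defined in the same way. We set
\[E_g(u,z) = a \int_M \langle \nabla u, \nabla z \rangle_g\, dv_g + \langle R_g, uz \rangle, \qquad E_g(u) = E_g(u,u).\]
By the H\"older and Sobolev inequalities, this is a bounded form on $H^1(M)$ which depends continuously on $g \in W^{1,q}$.
Approximation by smooth objects shows that these definitions are invariant under diffeomorphisms of class $W^{2,q}$, and that
\begin{equation}\label{eq-cc}
E_{w^{4/(n-2)}g}(u,z) = E_g(wu,wz) \quad \text{for positive } w \in W^{1,q}.
\end{equation}

\begin{lemma}\label{lemma-coer}
The map $u \mapsto \langle R_g,u^2 \rangle$ is sequentially weakly continuous on $H^1(M)$, and
\begin{equation}\label{eq-gar}
E_g(u) \ge c\|u\|_{H^1}^2 - C\|u\|_{L^2}^2.
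\end{equation}
If $Y_G(M,g)>0$, then $E_g$ is coercive on all of $H^1(M)$, and so $Y(M,g)>0$.
\end{lemma}
\begin{proof}
The first two claims hold because $H^1(M)$ is compactly embedded in $L^{2q/(q-2)}(M)$.
For smooth $u$, let $\bar u^2$ be the average of $u^2$ over $G$, with $\bar u \ge 0$.
Then $\bar u$ is Lipschitz and invariant, and $|\nabla \bar u|^2$ is at most the average of $|\nabla u|^2$ by the Cauchy--Schwarz inequality.
Also $\langle R_g,\bar u^2 \rangle = \langle R_g,u^2 \rangle$.
Hence $E_g(u) \ge E_g(\bar u) \ge c\|\bar u\|_{L^2}^2 = c\|u\|_{L^2}^2$ if $Y_G(M,g)>0$. Combine this with \eqref{eq-gar}.
\end{proof}

The energy has a simple form when the volume element is fixed.
Let $b$ be a smooth metric with connection $\nabla$, let $h$ be a trace-free field, and put $\gamma = be^h$, so that $dv_\gamma = dv_b$.
Let $\Gamma$ be the difference of the connections of $\gamma$ and $b$.
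Then $\Gamma^l_{il} = 0$, and therefore $\gamma^{ij}\Gamma^l_{ij} = -\nabla_i \gamma^{il}$ and
$\Ric[\gamma]_{ij} = \Ric[b]_{ij} + \nabla_l \Gamma^l_{ij} - \Gamma^l_{im}\Gamma^m_{jl}$.
Taking the trace and using $\nabla_l \gamma^{ij} = -\Gamma^i_{lm}\gamma^{mj} - \Gamma^j_{lm}\gamma^{im}$, we get
\[R_\gamma = -\nabla_i\nabla_j \gamma^{ij} + S_h, \qquad S_h := \gamma^{ij}\left(\Gamma^l_{im}\Gamma^m_{jl} + \Ric[b]_{ij}\right).\]
Thus, for $u$ with compact support,
\begin{equation}\label{eq-E}
E_{be^h}(u) = \int \left( a\gamma^{ij}\pa_i u\, \pa_j u + \nabla_j\gamma^{ij}\, \pa_i(u^2) + S_h u^2 \right) dv_b.
\end{equation}
If $h$ is bounded, then $|\nabla_j\gamma^{ij}| \le C|\nabla h|$ and $|S_h| \le C(|\nabla h|^2 + |\Ric[b]|)$.
We take \eqref{eq-E} as the definition of $E_{be^h}(u)$ whenever the integral converges absolutely.
Its lower order terms will be estimated by H\"older's inequality with $\frac1n + \frac12 + \frac1{2^*} = 1$.

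We need the positive mass theorem only for smooth metrics with conformally flat ends, and without its rigidity statement.
It is due to Schoen and Yau \cite{SY1, SY2}.
See also Witten \cite{Wi} for spin manifolds, and Brendle and Wang \cite{BW} for a recent proof in all dimensions.

\begin{thmx}[Positive mass theorem]\label{thm-PMT}
Let $N$ be a smooth complete connected Riemannian manifold of dimension $n \ge 3$ with nonnegative scalar curvature.
Suppose that the complement of a compact set consists of finitely many ends,
each isometric to the exterior of a ball in $\mr^n$ with a metric $w^{4/(n-2)}\delta$,
where $w = 1 + A|x|^{2-n} + O(|x|^{1-n})$ is harmonic. Then $A \ge 0$ in each end.
\end{thmx}

\subsection{Bubbles}
For $\la>0$, let
\[U_\la(x) = \left( \frac{2\la}{\la^2+|x|^2} \right)^{\frac{n-2}{2}} \quad \text{and} \quad \sigma_\la = U_\la^{\frac{4}{n-2}}\delta.\]
The {\it bubble} $U_\la$ gives equality in the Sobolev inequality $a\|\pa u\|_{L^2}^2 \ge Y_n\|u\|_{L^{2^*}}^2$ on $\mr^n$.
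The metric $\sigma_\la$ turns $\mr^n \cup \{\infty\}$ into the unit sphere, and $z \mapsto U_\la z$ is an isomorphism from $H^1(\ms^n,\sigma_\la)$ onto $\dot H^1(\mr^n)$.

A trace-free field $h$ on $(\mr^n,\delta)$ is also one for $\sigma_\la$, with the same pointwise norm. Define
\begin{align*}
\|h\|_\la^2 &= \int_{\mr^n} U_\la^2 \left( |\pa h|^2 + \frac{|h|^2}{\la^2+|x|^2} \right) dx,\\
[h] &= \|h\|_{L^\infty} + \|\pa h\|_{L^n(\mr^n)} + \left\| |x|^{-1}h \right\|_{L^n(\mr^n)}.
\end{align*}
Then $\|h(\la\, \cdot)\|_1 = \|h\|_\la$ and $[h(\la\, \cdot)] = [h]$.
The Christoffel symbols of $\sigma_\la$ are bounded by $C(\la^2+|x|^2)^{-1/2}$.
From this and Hardy's inequality on the sphere at the point $\infty$, we see that $\|h\|_\la$ is equivalent to the $H^1(\ms^n,\sigma_\la)$-norm of $h$, and that
\begin{equation}\label{eq-small}
\|h\|_\la + \|\nabla h\|_{L^n(\ms^n,\sigma_\la)} \le C[h].
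\end{equation}
Here all constants depend only on $n$.

For a vector field $V$, let $\mcl V$ be the trace-free part of the Lie derivative $L_V\sigma_\la$, viewed as an endomorphism.
It depends only on the conformal class, so on $\mr^n$
\begin{equation}\label{eq-L}
(\mcl V)_{ij} = \pa_iV^j + \pa_jV^i - \frac2n (\dv V)\delta_{ij}.
\end{equation}
The operator $\dv_{\sigma_\la}\mcl$ is elliptic and self-adjoint on $\ms^n$, and its kernel consists of the conformal Killing fields.
Hence each trace-free field $h \in H^1(\ms^n)$ has a unique York decomposition \cite{Yo}
\[h = \Pi_\la h + \mcl V, \qquad \dv_{\sigma_\la}(\Pi_\la h) = 0,\]
with $V \in H^2(\ms^n)$ orthogonal to the conformal Killing fields. We define
\begin{equation}\label{eq-Psi}
\Psi_\la h = \frac{n-2}{2n} \dv_{\sigma_\la} V
\end{equation}
and call $U_\la(1+\Psi_\la h)$ the {\it corrected bubble}.
Both $\Pi_\la$ and $\Psi_\la$ are pseudo-differential operators of order zero which commute with the isometries of $\sigma_\la$.
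They are bounded on $H^1(\ms^n,\sigma_\la)$ and on $L^s(\ms^n,\sigma_\la)$ for $1<s<\infty$, with norms independent of $\la$.
The elliptic estimate for $V$ and the identity $(\dv_{\sigma_\la}h)_j = U_\la^{-2^*}\pa_i(U_\la^{2^*}h_{ij})$ give
\begin{equation}\label{eq-ell}
\|h - \Pi_1h\|_1 \le C \left( \|U_1 \dv h\|_{L^2(\mr^n)} + \|U_1 \jx^{-1} h\|_{L^2(\mr^n)} \right).
\end{equation}

\subsection{A normal form of the metric}\label{subsec-metric}
Let $p \in M$ have an orbit of $k<\infty$ points, let $H$ be its stabilizer, and put $N = M \setminus Gp$.
Choose smooth coordinates $y$ centered at $p$ in which $H$ acts linearly and $g(0) = \delta$. Then $H \subset O(n)$.
The inversion $x = y/|y|^2$ identifies a punctured neighborhood of $p$ with the exterior of a ball, which we call an {\it end} of $N$.
We carry these coordinates to the other $k-1$ ends by elements of $G$.
Every element of $G$ then maps ends to ends by orthogonal transformations.
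Fix a smooth $G$-invariant metric $b$ on $N$ which equals $\delta$ far out in each end, and set
\[\alpha = \frac12\left(1-\frac nq\right) \in \left(0,\frac12\right).\]
The condition \eqref{eq-gauge} below is known in general relativity as the Dirac gauge \cite{Di}.
Our construction is modeled on that of harmonic coordinates at infinity by Bartnik \cite{Ba}.

\begin{lemma}\label{lemma-gauge}
There are a $G$-equivariant diffeomorphism $F$ of $N$ of class $W^{2,q}_{\rm loc}$, with $|F(x)|/|x| \to 1$ in each end,
and a $G$-invariant trace-free field $h \in W^{1,q}_{\rm loc}$ on $(N,b)$, such that $\hg := be^h$ is conformal to $F_*g$ and the following holds for some $R_0>0$.
In each end, $b = \delta$ and
\begin{equation}\label{eq-gauge}
\pa_j (e^{-h})_{ij} = 0 \quad \text{for } |x| \ge R_0,
\end{equation}
and
\begin{equation}\label{eq-dec}
\sup_{r<|x|<2r} |h| + \left( r^{q-n} \int_{r<|x|<2r} |\pa h|^q dx \right)^{1/q} \le Cr^{-\alpha} \quad \text{for } r \ge R_0.
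\end{equation}
\end{lemma}
\begin{proof}
Let $X$ be the space of matrix-valued functions on $\mr^n$ with finite norm
\[\|A\|_X^q = \int_{\mr^n} \left( |A|^q + \jx^q|\pa A|^q \right) \jx^{\alpha q-n} dx.\]
Since $q>n$, we have $|A(x)| \le C\|A\|_X \jx^{-\alpha}$, and $X$ is a Banach algebra. Test functions are dense in $X$.

In the coordinates $x$, the metric $|x|^4g$ has the matrix $\mathcal{R}(x) g(y) \mathcal{R}(x)$, where $\mathcal{R}(x)$ is the reflection $I - 2|x|^{-2}x \otimes x$.
Put
\[\gamma = \delta + \chi_R\, \mathcal{R}(x)(g(y)-\delta)\mathcal{R}(x) \quad \text{on } \mr^n.\]
Morrey's inequality gives $|g(y)-\delta| \le C|x|^{-2\alpha}$.
Moreover, $|\pa_x (g(y))|^q |x|^{(\alpha+1)q-n}dx = |\pa_y g|^q |y|^{\alpha q}dy$.
Hence $\|\gamma-\delta\|_X \to 0$ as $R \to \infty$.
The metric $\gamma$ is $H$-invariant, and it is conformal to $g$ for $|x|>2R$.

We look for a map $F_0 = \mathrm{id}+V$ whose components are harmonic for the metric $\gamma' = J^{2/n}\gamma$, where $J = \det DF_0/\sqrt{\det\gamma}$.
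With $A = DV$, this means that the rows of
\[\det(I+A)^{\theta} (\det\gamma)^{1/n} (I+A)\gamma^{-1} =: I + A + \theta(\tr A)I + \mathcal{N}(\gamma,A)\]
are divergence-free. Equivalently,
\[\mathcal{D}V = -\dv \mathcal{N}(\gamma,DV), \qquad \mathcal{D}V := \Delta V + \theta\, \nabla \dv V.\]
Near $(\delta,0)$ we have $\|\mathcal{N}(\gamma,A)\|_X \le C(\|\gamma-\delta\|_X + \|A\|_X^2)$,
and the derivative of $\mathcal{N}$ in $A$ has norm at most $C(\|\gamma-\delta\|_X + \|A\|_X)$.

The operator $\mathcal{D}$ is elliptic, so $T = D\mathcal{D}^{-1}\dv$ is a Fourier multiplier whose symbol is smooth off the origin and homogeneous of degree zero.
It is bounded on $L^q(\jx^s dx)$ for $-n<s<n(q-1)$, because these are Muckenhoupt weights \cite{CF}.
Both $\alpha q-n$ and $(\alpha+1)q-n$ lie in this range, and $T$ commutes with derivatives. Hence $T$ is bounded on $X$.
By density, for every $B \in X$ we have $TB = DV$ for some $V$ with $\mathcal{D}V = \dv B$.

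For large $R$, the map $A \mapsto -T\mathcal{N}(\gamma,A)$ is therefore a contraction of a small ball of $X$.
Its fixed point $A$ is $H$-invariant by uniqueness. Let $V$ be the primitive of $A$ with $V(0) = 0$.
It is $H$-equivariant, $|V| \le C\jx^{1-\alpha}$, and we may assume that $|DV| \le \frac12$.
So $F_0$ is a bi-Lipschitz diffeomorphism of $\mr^n$ of class $W^{2,q}_{\rm loc}$.
The metric $(F_0)_*\gamma'$ has determinant one, and the coordinate functions are harmonic for it.
If we write it as $e^h$, this says that $\tr h = 0$ and $\pa_j(e^{-h})_{ij} = 0$.
Its matrix at $F_0(x)$ is the value at $x$ of $J^{2/n}(I+A)^{-T}\gamma(I+A)^{-1} \in I+X$, which gives \eqref{eq-dec}.

Finally, for large $R'$, the map $\mathrm{id} + \chi_{R'}V$ is an $H$-equivariant diffeomorphism which is the identity on $B_{R'}$ and equals $F_0$ outside $B_{2R'}$.
Carry it to all ends by $G$ and extend it by the identity. This defines $F$.
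Let $\hg$ be the metric conformal to $F_*g$ with $dv_{\hg} = dv_b$. It is $G$-invariant, and it equals $(F_0)_*\gamma'$ far out.
\end{proof}

\section{An existence criterion}\label{sec-cri}
For a continuous $G$-invariant function $f$ which is positive somewhere, set
\[\Theta_G(f) = \inf \left\{ E_g(u) : u \in H^1_G(M),\ \int_M f|u|^{2^*}dv_g = 1 \right\}.\]
In particular, $\Theta_G(1) = Y_G(M,g)$. Criteria of the following type are well known for smooth metrics; compare \cite{Au, ES, HV, Ki}.

\begin{prop}\label{prop-cri}
Suppose that $f = 1$ or $Y(M,g)>0$. If $\Theta_G(f)<\Theta^*_G(f)$, then $\Theta_G(f)$ is attained by a positive function $u \in W^{1,q}(M)$,
and $u^{4/(n-2)}g$ has scalar curvature $\Theta_G(f)f$.
\end{prop}
\begin{proof}
Write $\Theta = \Theta_G(f)$. By Lemma \ref{lemma-coer}, $\Theta$ is finite and a minimizing sequence $u_j \ge 0$ is bounded in $H^1(M)$.
As $g$ is continuous, the concentration-compactness lemma of Lions \cite{Li} holds with the Euclidean constant.
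Along a subsequence we have $u_j \rightharpoonup u$ in $H^1_G(M)$ and, as measures,
\[u_j^{2^*}dv_g \rightharpoonup u^{2^*}dv_g + \sum_x \nu_x\delta_x, \qquad
\lim_{j \to \infty} a|\nabla u_j|^2dv_g \ge a|\nabla u|^2dv_g + Y_n\sum_x \nu_x^\theta\delta_x.\]
The limits are finite and invariant, so the atoms fill finite orbits $Gx_i$, $i \ge 1$.
Let $k_i = \# Gx_i$, $t_i = k_if(x_i)\nu_{x_i}$ and $t_0 = \int_M fu^{2^*}dv_g$. Then $\sum_{i \ge 0}t_i = 1$, and by Lemma \ref{lemma-coer},
\begin{equation}\label{eq-cc-ineq}
\Theta \ge E_g(u) + Y_n\sum_{i \ge 1} k_i\nu_{x_i}^\theta, \qquad E_g(u) \ge \Theta\, (t_0)_+^\theta.
\end{equation}

If $\Theta \le 0$, then $f = 1$ and $0 \le t_0 \le 1$, so $E_g(u) \ge \Theta$. Hence there are no atoms, and $u$ is a minimizer.
If $\Theta>0$, pick $\Theta' \in (\Theta,\Theta^*_G(f))$. By \eqref{eq-thr} and \eqref{eq-cc-ineq},
\[\Theta \ge \Theta\, (t_0)_+^\theta + \Theta'\sum_{i \ge 1}(t_i)_+^\theta.\]
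Since $\sum_{i \ge 0}(t_i)_+^\theta \ge 1$, it follows that $t_i \le 0$ for all $i \ge 1$.
Then $t_0 \ge 1$, and \eqref{eq-cc-ineq} shows that $t_0 = 1$ and $E_g(u) = \Theta$.

The minimizer satisfies $E_g(u,z) = \Theta\int_M fu^{2^*-1}z\, dv_g$ for invariant $z$.
Neither side changes when $z$ is replaced by its average over $G$, so the identity holds for all $z \in H^1(M)$.
Lemma \ref{lemma-reg} and \eqref{eq-cc} complete the proof.
\end{proof}

\section{The strict inequality}\label{sec-str}
This section is devoted to the following result.

\begin{prop}\label{prop-main}
Assume that $Y(M,g)>0$. Let $p$ have an orbit of $k<\infty$ points, and let $f$ be a continuous $G$-invariant function satisfying $f(p) = 1$ and \eqref{eq-flat}. If
\begin{equation}\label{eq-contra}
\Theta_G(f) \ge k^{2/n}Y_n,
\end{equation}
then $k = 1$, and $Y(M,g)$ is attained by a positive $G$-invariant function $u \in W^{1,q}(M)$ such that $(M,u^{4/(n-2)}g)$ is isometric to $\ms^n$.
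\end{prop}

We first prove two estimates for arbitrary trace-free fields on $\mr^n$. They do not involve \eqref{eq-contra}.

\subsection{The energy of the corrected bubble}
\begin{lemma}\label{lemma-corr}
There is $c_0 = c_0(n)>0$ with the following property. For every $\ep>0$ there is $\eta = \eta(n,\ep)>0$ such that,
if $h$ is a trace-free field on $\mr^n$ with $[h] \le \eta$ and $\la>0$, then $u = U_\la(1+\Psi_\la h)$ satisfies
\[E_{e^h}(u) - Y_n\|u\|_{L^{2^*}(\mr^n)}^2 \le -c_0\|\Pi_\la h\|_\la^2 + \ep\|h\|_\la^2.\]
\end{lemma}
\begin{proof}
We work on $(\ms^n,\sigma)$ with $\sigma = \sigma_\la$, and omit the index $\la$. For $\psi \in H^1(\ms^n)$ put
\[D(h,\psi) = E_{\sigma e^h}(1+\psi) - Y_n\|1+\psi\|_{L^{2^*}(\ms^n)}^2.\]
By \eqref{eq-cc} and the density of $C^\infty_c(\mr^n)$ in $H^1(\ms^n)$, the quantity to be estimated is $D(h,\Psi h)$.

Expand the integrand of \eqref{eq-E} to second order in $(h,\nabla h,\psi,\nabla\psi)$, noting that $\gamma^{ij}\Ric[\sigma]_{ij} = (n-1)\tr e^{-h}$.
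For $|h| \le 1$ the remainder is bounded by a constant times
\[|h|\left( |\nabla h|^2 + |h|^2 + |\nabla\psi|^2 + \psi^2 \right) + |\nabla h||\psi||\nabla\psi| + |\nabla h|^2\left( |\psi| + \psi^2 \right).\]
By \eqref{eq-small} and the H\"older and Sobolev inequalities, its integral is at most $C\eta(\|h\|_{H^1}^2 + \|\psi\|_{H^1}^2)$.
The function $\psi \mapsto \|1+\psi\|_{L^{2^*}}^2$ is of class $C^2$ near $0 \in L^{2^*}$.
The constant and linear terms of $D$ vanish, and $\|\Psi h\|_{H^1} \le C\|h\|_{H^1} \le C\eta$. Therefore
\begin{equation}\label{eq-D}
D(h,\Psi h) = D_2(h,\Psi h) + o(1)\|h\|_{H^1}^2,
\end{equation}
where $D_2$ is a bounded quadratic form on $H^1 \times H^1$, and $o(1) \to 0$ uniformly in $h$ as $\eta \to 0$.

It remains to show that
\begin{equation}\label{eq-D2}
D_2(h,\Psi h) = -\frac14\int_{\ms^n} \left( |\nabla\Pi h|^2 + 2|\Pi h|^2 \right) dv_\sigma.
\end{equation}
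By density we may assume that $h$ is smooth.
The functional $\mathcal{S}(\gamma) = \int R_\gamma dv_\gamma - Y_n \mathrm{Vol}(\gamma)^\theta$ on metrics has $\sigma$ as a critical point,
and $D(th,t\psi) = \mathcal{S}\left((1+t\psi)^{4/(n-2)}\sigma e^{th}\right)$ for smooth $\psi$ and small $t$.
So $D_2(h,\psi)$ is one half of the Hessian of $\mathcal{S}$ at $\sigma$ in the direction $h + \frac{4}{n-2}\psi\sigma$.
For $\psi = \Psi h$, this direction is $\Pi h + L_V\sigma$ by \eqref{eq-Psi}.
Since $\mathcal{S}$ is invariant under diffeomorphisms, $L_V\sigma$ lies in the kernel of the Hessian. Thus $D_2(h,\Psi h) = D_2(\tau,0)$ with $\tau = \Pi h$.
From \eqref{eq-E} we read off
\[D_2(\tau,0) = \int_{\ms^n} \left( -\frac14|\nabla\tau|^2 + \frac12\nabla_m\tau_{il}\nabla_l\tau_{im} + \frac{n-1}{2}|\tau|^2 \right) dv_\sigma.\]
As $\tau$ is trace-free and divergence-free, integration by parts and the Ricci identity give
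$\int \nabla_m\tau_{il}\nabla_l\tau_{im} = -n\int|\tau|^2$. This proves \eqref{eq-D2}.
\end{proof}

\subsection{The choice of the scale}
The gain in Lemma \ref{lemma-corr} involves only $\Pi_\la h$, whereas the error involves all of $h$.
The condition $\dv h = 0$ does not suffice to compare the two: a constant trace-free matrix is divergence-free and has the form $\mcl V$.
We exclude such fields by looking at all larger scales.
Put $\beta = \alpha/2$. We say that $\la$ is a {\it good scale} for $h$ if
\[\mu^\beta\|h\|_\mu \le \la^\beta\|h\|_\la < \infty \quad \text{for all } \mu \ge \la.\]

\begin{lemma}\label{lemma-good}
There is $C_1 = C_1(n,\beta)$ such that, whenever $\la$ is a good scale for a trace-free field $h$ on $\mr^n$,
\[\|h\|_\la^2 \le C_1\left( \|\Pi_\la h\|_\la^2 + \|U_\la\dv h\|_{L^2(\mr^n)}^2 \right).\]
\end{lemma}
\begin{proof}
By scaling we may take $\la = 1$. If the claim is false, there are trace-free fields $h_j$ with
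\[\|h_j\|_1 = 1, \qquad \|h_j\|_\mu \le \mu^{-\beta} \ \text{ for } \mu \ge 1, \qquad \|\Pi_1h_j\|_1 + \|U_1\dv h_j\|_{L^2} \to 0.\]
We may assume that $h_j \to h$ weakly in $H^1(\ms^n)$ and strongly in $L^2_{\rm loc}(\mr^n)$. Since $U_\mu^2 \ge \mu^{2-n}$ on $B_\mu$,
\begin{equation}\label{eq-avg}
\mu^{-n}\int_{B_\mu}|h_j|^2dx \le 2\mu^{-2\beta} \quad \text{for } \mu \ge 1.
\end{equation}
Summing over dyadic annuli, we get $\int_{|x|>r}U_1^2\jx^{-2}|h_j|^2dx \le Cr^{2-n}$ for $r \ge 1$.
So $U_1\jx^{-1}h_j$ converges strongly in $L^2(\mr^n)$, and \eqref{eq-ell} shows that $h \ne 0$.

On the other hand, $\Pi_1h = 0$ and $\dv h = 0$ on $\mr^n$. Hence $h = \mcl V$, and by \eqref{eq-L} we have $\Delta V + \theta\,\nabla\dv V = 0$.
Taking the divergence gives $\Delta\dv V = 0$. Thus $\Delta^2V = 0$ and $\Delta^2h = 0$ on $\mr^n$.
The interior estimate for biharmonic functions and \eqref{eq-avg} yield
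\[\sup_{B_{\mu/2}}|h|^2 \le C\mu^{-n}\int_{B_\mu}|h|^2dx \le C\mu^{-2\beta}.\]
Letting $\mu \to \infty$, we find $h = 0$, a contradiction.
\end{proof}

\subsection{Improved decay of the metric}
From now on we assume the hypotheses of Proposition \ref{prop-main}, and $N$, $b$, $F$ and $\hg = be^h$ are as in Lemma \ref{lemma-gauge}.
Put $\hat f = f \circ F^{-1}$, so that $\hat f = 1 + o(|x|^{2-n})$ in each end.

Let $\mch$ be the completion of $C^\infty_c(N)$ in the norm $\|\nabla u\|_{L^2(N,b)}$. It is embedded in $L^{2^*}(N,b)$.
By \eqref{eq-dec} we have $\nabla h \in L^n \cap L^q$.
Hence \eqref{eq-E} shows that $E_{\hg}$ is bounded on $\mch$, and that $E_{\hg}(u) \ge c\|\nabla u\|_{L^2}^2 - C\|u\|_{L^{2^*}}^2$.
By \eqref{eq-cc} we also have $E_{\hg}(u) \ge Y(M,g)\|u\|_{L^{2^*}}^2$. Therefore $E_{\hg}$ is coercive on $\mch$.
Moreover, \eqref{eq-contra}, \eqref{eq-cc} and density give
\begin{equation}\label{eq-sob}
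E_{\hg}(u) \ge k^{2/n}Y_n\left( \int_N \hat f|u|^{2^*}dv_b \right)_+^\theta \quad \text{for all $G$-invariant } u \in \mch.
\end{equation}

\begin{lemma}\label{lemma-L2}
In each end, $\int_{|x|>R_0}\left( |\pa h|^2 + |x|^{-2}|h|^2 \right)dx < \infty$.
\end{lemma}
\begin{proof}
It suffices to consider the end at $p$. Let $\ep>0$ and $0<\eta \le \eta(n,\ep)$ be small numbers, to be fixed below in terms of $n$ and $\beta$ only.
By \eqref{eq-dec} there is $R>R_0$ such that the $H$-invariant field $\bh = \chi_Rh$ on $\mr^n$ satisfies $[\bh] \le \eta$.
In this proof, $C$ may depend on $R$.
Summing \eqref{eq-dec} over dyadic annuli and using $0<2\alpha<n-2$, we find
\begin{equation}\label{eq-t}
t := \|\bh\|_\la \le C\la^{-\alpha} \quad \text{for } \la \ge 1.
\end{equation}

\medskip \noindent \textsc{Step 1.} We claim that, for all large $\la$,
\begin{equation}\label{eq-step1}
c_0\|\Pi_\la\bh\|_\la^2 \le \ep t^2 + C\left( \la^{2-n} + \la^{1-\frac n2}t + t^{2^*} \right).
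\end{equation}
Let $\psi = \Psi_\la\bh$, $u = U_\la(1+\psi)$ and $\gamma = e^{\bh}$.
Choose smooth radial functions $\zeta_1,\zeta_2 \ge 0$ with $\zeta_1^2+\zeta_2^2 = 1$, $\zeta_1 = 0$ on $B_{2R}$ and $\zeta_2 = 0$ outside $B_{3R}$.
The function $\zeta_1u$ is $H$-invariant, because $H$ acts by isometries of $\sigma_\la$. It is supported where $\gamma = \hg$.
Its $k$ translates form a $G$-invariant element of $\mch$, and \eqref{eq-sob} becomes
\begin{equation}\label{eq-test}
E_\gamma(\zeta_1u) \ge Y_n\left( \int_{\mr^n}\hat f\zeta_1^{2^*}|u|^{2^*}dx \right)_+^\theta.
\end{equation}
Since $|\hat f\zeta_1^{2^*}-1| \le C\jx^{2-n}$, the last integral differs from $\int|u|^{2^*}dx$ by at most
\[C\int_{\mr^n}|x|^{2-n}U_\la^{2^*}dx + C\int_{\ms^n}|\psi|^{2^*}dv_{\sigma_\la} \le C\left( \la^{2-n} + t^{2^*} \right).\]
Also $\int|u|^{2^*}dx \to |\ms^n|$ as $\la \to \infty$, by \eqref{eq-t}.
So the right side of \eqref{eq-test} is at least $Y_n\|u\|_{L^{2^*}}^2 - C(\la^{2-n}+t^{2^*})$.

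For small $\eta$, the form $E_\gamma$ is nonnegative on $\dot H^1(\mr^n)$, by \eqref{eq-E} and the Sobolev inequality. Hence
\begin{align*}
E_\gamma(\zeta_1u) &= E_\gamma(u) - E_\gamma(\zeta_2u) + a\int_{\mr^n}\left( |\nabla\zeta_1|_\gamma^2 + |\nabla\zeta_2|_\gamma^2 \right)u^2dx\\
&\le E_\gamma(u) + C\la^{2-n}\left( 1 + \int_{B_{3R}}\psi^2dx \right).
\end{align*}
For $\la \ge 3R$ we have $dx \le \la^ndv_{\sigma_\la}$ on $B_{3R}$.
We use H\"older's inequality, the boundedness of $\Psi_\la$ on $L^s$ with $s = 2 \cdot 2^*$, the bound $|\bh| \le 1$, and the Sobolev inequality. They give
\[\int_{B_{3R}}\psi^2dx \le C\left( \la^n\int_{\ms^n}|\psi|^sdv_{\sigma_\la} \right)^{1/2^*}
\le C\left( \la^n\int_{\ms^n}|\bh|^{2^*}dv_{\sigma_\la} \right)^{1/2^*} \le C\la^{\frac n2-1}t.\]
Putting these estimates into \eqref{eq-test}, we obtain
\[E_\gamma(u) - Y_n\|u\|_{L^{2^*}}^2 \ge -C\left( \la^{2-n} + \la^{1-\frac n2}t + t^{2^*} \right).\]
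Now \eqref{eq-step1} follows from Lemma \ref{lemma-corr}.

\medskip \noindent \textsc{Step 2.}
By \eqref{eq-gauge}, $|\dv\bh| \le C_2\eta|\pa\bh|$ outside $B_{2R}$, with $C_2 = C_2(n)$. Therefore
\[\|U_\la\dv\bh\|_{L^2}^2 \le C_2^2\eta^2t^2 + C\la^{2-n}.\]
We fix $\ep$ and $\eta$ so that $C_1(\ep/c_0 + C_2^2\eta^2) \le \frac12$.
If $\la$ is a large good scale for $\bh$, then Lemma \ref{lemma-good} and \eqref{eq-step1} give
\[t^2 \le \frac12t^2 + C\left( \la^{2-n} + \la^{1-\frac n2}t + t^{2^*} \right).\]
Because $2^*>2$ and $t \to 0$ as $\la \to \infty$, there is $\la_0$ such that
\begin{equation}\label{eq-step2}
\|\bh\|_\la \le C\la^{1-\frac n2} \quad \text{for every good scale } \la \ge \la_0.
\end{equation}

\medskip \noindent \textsc{Step 3.}
Let $\la \ge \la_0$ be arbitrary. The function $\mu \mapsto \mu^\beta\|\bh\|_\mu$ is continuous, and it tends to zero by \eqref{eq-t}.
So it attains its maximum over $[\la,\infty)$ at some $\mu$, and this $\mu$ is a good scale. By \eqref{eq-step2} and $\beta<\frac n2-1$,
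\[\la^\beta\|\bh\|_\la \le \mu^\beta\|\bh\|_\mu \le C\mu^{\beta+1-\frac n2} \le C\la^{\beta+1-\frac n2}.\]
Thus $\int\la^{n-2}U_\la^2|\pa\bh|^2dx \le C$ for all $\la \ge \la_0$.
Since $\la^{n-2}U_\la^2$ increases to $2^{n-2}$, we conclude that $\pa\bh \in L^2(\mr^n)$.
Finally, apply Hardy's inequality to the compactly supported functions $(|\bh|-\kappa)_+$ and let $\kappa \to 0$. This gives $|x|^{-1}\bh \in L^2(\mr^n)$.
\end{proof}

\subsection{The mass}
Let $Z$ be the Banach space of continuous trace-free fields $\xi$ on $(N,b)$ which tend to zero at infinity and have finite norm
\[\|\xi\|_{L^\infty} + \|\nabla\xi\|_{L^2} + \|\nabla\xi\|_{L^q}.\]
This norm controls $\|\nabla\xi\|_{L^n}$. By Lemma \ref{lemma-L2}, $h \in Z$.
Smooth fields with compact support are dense in $Z$: one cuts off, using Hardy's inequality and $q>n$, and then mollifies.

For $\xi \in Z$ and $v \in \mch$, the integral \eqref{eq-E} converges absolutely for $u = 1+v$, and
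\[E_{be^\xi}(1+v) = \int_N S_\xi\, dv_b + 2E_{be^\xi}(1,v) + E_{be^\xi}(v).\]
The three terms are a number, a bounded linear functional on $\mch$ and a bounded quadratic form on $\mch$.
Each is a $C^1$ function of $\xi \in Z$, because the integrand is a polynomial in $\nabla\xi$ whose coefficients are smooth in $\xi$.
Let $Z_+$ be the open set of those $\xi \in Z$ for which $E_{be^\xi}$ is coercive on $\mch$. It contains $h$. For $\xi \in Z_+$ we define the {\it mass}
\[\mfm(\xi) = -\min_{v \in \mch}E_{be^\xi}(1+v).\]
For a similar variational description of the mass of smooth metrics, see Hermann and Humbert \cite{HH}.
The minimizer $v_\xi$ is unique, $\mfm$ is of class $C^1$ on $Z_+$, and $w_\xi = 1+v_\xi$ solves
\begin{equation}\label{eq-w}
E_{be^\xi}(w_\xi,z) = 0 \quad \text{for all } z \in \mch.
\end{equation}

\begin{lemma}\label{lemma-w}
Suppose that $\xi = h$, or that $\xi \in Z_+$ is smooth with compact support.
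Then $w_\xi$ belongs to $W^{1,q}_{\rm loc}$, is positive, and tends to $1$ in each end.
\end{lemma}
\begin{proof}
Regularity follows from Lemma \ref{lemma-reg}. In an end, and with the notation of \eqref{eq-lin}, the function $v = v_\xi$ satisfies $\mathcal{A}v = \pa_iP^i - Q$.
Rescale the annulus $\{r<|x|<4r\}$ to unit size.
By \eqref{eq-dec}, the norms of $P$ in $L^q$ and of $Q$ in $L^{q/2}$ become $O(r^{-\alpha})$, and the norm of $v$ in $L^{2^*}$ becomes $O(r^{1-n/2})$.
The local boundedness estimate of \cite{St} then shows that $v \to 0$ at infinity.
So $z = (-w_\xi)_+$ has compact support. By \eqref{eq-w} its energy vanishes, and hence $z = 0$. Lemma \ref{lemma-reg} now gives $w_\xi>0$.
\end{proof}

\begin{lemma}\label{lemma-pos}
We have $\mfm \ge 0$ on $Z_+$.
\end{lemma}
\begin{proof}
By continuity, we may assume that $\xi$ is smooth with compact support.
Then $w = w_\xi$ is smooth and positive. Far out in the $i$-th end it is harmonic, so $w = 1 + A_i|x|^{2-n} + O(|x|^{1-n})$.
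The metric $w^{4/(n-2)}be^\xi$ is complete and scalar-flat, so $A_i \ge 0$ by Theorem \ref{thm-PMT}. Integrating by parts,
\[\mfm(\xi) = -a\sum_{i=1}^k\lim_{r \to \infty}\int_{|x|=r}w\,\pa_rw = a(n-2)|\ms^{n-1}|\sum_{i=1}^kA_i \ge 0. \qedhere\]
\end{proof}

\begin{lemma}\label{lemma-neg}
We have $\mfm(h) \le 0$.
\end{lemma}
\begin{proof}
The minimizer $v_h$ is $G$-invariant by uniqueness. So it suffices to show that $E_{\hg}(1+v) \ge 0$ for every $G$-invariant $v \in C^\infty_c(N)$.
Let $\rho$ be a smooth $G$-invariant function on $N$ which equals $|x|$ for $|x| \ge R_0$ in each end, and put
\[\phi_\la(r) = (1+r^2/\la^2)^{-\frac{n-2}{2}}, \qquad \Phi_\la = \phi_\la \circ \rho, \qquad I_n = \int_{\mr^n}\jx^{-2n}dx.\]
We will test \eqref{eq-sob} with $\Phi_\la+v \in \mch$. Note that $0<\Phi_\la \le 1$, and that $\Phi_\la \to 1$ in $C^1_{\rm loc}$ as $\la \to \infty$.

Consider the three terms of \eqref{eq-E} for $u = \Phi_\la$.
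The second one tends to zero, because $\nabla_j\hg^{ij}$ has compact support by \eqref{eq-gauge}.
The third one tends to $\int_NS_h\,dv_b$, because $S_h \in L^1$ by Lemma \ref{lemma-L2}.
For the first one, work in an end and put $K = e^{-h}-I$. Then $\dv K = 0$ and $|\tr K| \le C|h|^2$. By the divergence theorem and Lemma \ref{lemma-L2},
\[\kappa(r) := \int_{|x|=r}K_{ij}\frac{x_ix_j}{r} = \kappa(R_0) + \int_{R_0<|x|<r}\tr K\,dx = o(r^2) \quad \text{as } r \to \infty.\]
The integral $\int_0^\infty r\phi_\la'(r)^2dr$ is finite and independent of $\la$, and $\phi_\la' \to 0$ locally uniformly. It follows that
\[\int_{|x|>R_0}K_{ij}\,\pa_i\Phi_\la\,\pa_j\Phi_\la\,dx = \int_{R_0}^\infty\frac{\kappa(r)}{r^2}\,r\phi_\la'(r)^2dr \to 0.\]
Since $\phi_\la(|x|)$ is a multiple of $U_\la$, the first term therefore equals
\[ka\int_{\mr^n}\phi_\la'(|x|)^2dx + o(1) = kY_nI_n^\theta\la^{n-2} + o(1).\]
Moreover, $E_{\hg}(\Phi_\la,v) \to E_{\hg}(1,v)$. Altogether,
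\[E_{\hg}(\Phi_\la+v) = kY_nI_n^\theta\la^{n-2} + E_{\hg}(1+v) + o(1).\]

On the other hand, $\hat f = 1+o(|x|^{2-n})$ gives $\int_N\hat f|\Phi_\la+v|^{2^*}dv_b = kI_n\la^n + o(\la^2)$.
So the right side of \eqref{eq-sob} is $kY_nI_n^\theta\la^{n-2} + o(1)$. Letting $\la \to \infty$, we obtain $E_{\hg}(1+v) \ge 0$.
\end{proof}

We finish by a first variation argument, as in the rigidity part of \cite{SY1}.

\begin{proof}[Completion of the proof of Proposition \ref{prop-main}]
Let $w = w_h$ and $\tg = w^{4/(n-2)}\hg$. By Lemma \ref{lemma-w}, $\tg$ is a complete $G$-invariant metric of class $W^{1,q}_{\rm loc}$ which tends to $\delta$ in each end.
By \eqref{eq-w} and \eqref{eq-cc}, its scalar curvature vanishes.

Lemmas \ref{lemma-pos} and \ref{lemma-neg} show that $h$ minimizes $\mfm$ on the open set $Z_+$.
Let $\xi \in W^{1,q}$ be a trace-free field with compact support, and put $\tg_t = w^{4/(n-2)}be^{h+t\xi}$.
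Choose $\zeta \in C^\infty_c(N)$ equal to $1$ near the support of $\xi$. By \eqref{eq-w} and \eqref{eq-cc}, at $t = 0$ we have
\[0 = -\frac{d}{dt}\mfm(h+t\xi) = \frac{d}{dt}E_{be^{h+t\xi}}(\zeta w) = \frac{d}{dt}\langle R_{\tg_t},\zeta^2 \rangle
= -\left\langle \Ric[\tg] - \frac12R_{\tg}\,\tg,\ \frac{d\tg_t}{dt} \right\rangle.\]
The last equality is the first variation formula for the total scalar curvature.
It extends from smooth metrics because both sides are continuous functions of the metric and its variation in $W^{1,q}$.
The exponential is a diffeomorphism from the trace-free symmetric matrices onto the positive definite matrices of determinant one.
So, as $\xi$ varies, $d\tg_t/dt$ runs through all $\tg$-trace-free symmetric tensors in $W^{1,q}$ with compact support.
Together with $R_{\tg} = 0$, this gives $\Ric[\tg] = 0$.

By Lemma \ref{lemma-Ric}, $\tg$ is smooth in harmonic coordinates.
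Since $\tg \to \delta$ in each of the $k$ ends, the volume of a ball of radius $r$ with a fixed center is $(k+o(1))|B_1|r^n$ as $r \to \infty$.
The Bishop--Gromov theorem and its equality case show that $k = 1$ and that $(N,\tg)$ is isometric to $\mr^n$.
The compact group $G$ acts on this space by Euclidean motions, so it has a fixed point, which we take as the origin.

We have obtained a conformal diffeomorphism $\Xi$ of class $W^{2,q}_{\rm loc}$ from $(M \setminus \{p\},g)$ onto $\mr^n$.
Write $\Xi^*\sigma_1 = u^{4/(n-2)}g$. Then $u$ is positive and $G$-invariant.
By \eqref{eq-cc}, the map $z \mapsto u \cdot (z \circ \Xi)$ is a bijection between the $H^1$ functions with compact support in $\ms^n \setminus \{\infty\}$ and those with compact support in $M \setminus \{p\}$,
and it preserves the energy and the $L^{2^*}$-norm.
These functions are dense in $H^1(\ms^n)$ and $H^1(M)$, and both energies are coercive. So the map extends to an isomorphism, which sends $1$ to $u$.
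Hence $Y(M,g) = Y_n$, and $u$ attains it.
By Lemma \ref{lemma-reg}, $u$ is positive and of class $W^{1,q}$ on all of $M$.
Passing to metric completions, we see that $\Xi$ extends to an isometry from $(M,u^{4/(n-2)}g)$ onto $\ms^n$.
\end{proof}

\section{Existence results}\label{sec-ex}
\subsection{Proof of Theorems \ref{thm-HV} and \ref{thm-rough}}
Suppose that $G$ has an orbit of $k$ points and that $Y_G(M,g) \ge k^{2/n}Y_n$.
Then $Y(M,g)>0$ by Lemma \ref{lemma-coer}, and Proposition \ref{prop-main} applies with $f = 1$.
So $k = 1$, and there is a positive $G$-invariant minimizer $u \in W^{1,q}(M)$ of $Y(M,g)$ such that $u^{4/(n-2)}g$ is round.
This proves Theorem \ref{thm-rough} (1).

In the situation just described, $u$ attains $Y_G(M,g)$ as well.
In every other situation $Y_G(M,g)<\Theta^*_G(1)$, the right side being infinite if there is no finite orbit, and Proposition \ref{prop-cri} provides a minimizer.
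This proves Theorem \ref{thm-rough} (2).

If $g$ is smooth, then the function $u$ above is smooth by Lemma \ref{lemma-reg}, and the isometry onto $\ms^n$ is smooth by the Myers--Steenrod theorem.
So \eqref{eq-HV} can fail only if $G$ has a fixed point and $(M,g)$ is conformally diffeomorphic to $\ms^n$. This is Theorem \ref{thm-HV}. \qed

\subsection{Proof of Theorem \ref{thm-ps}}
Rescaling a metric multiplies its scalar curvature by a positive constant, so we may assume that $f(p) = 1$.
Then $\Theta^*_G(f) = k^{2/n}Y_n$ with $k = \# Gp$.
The conclusion of Proposition \ref{prop-main} is excluded by hypothesis, and so $\Theta_G(f)<\Theta^*_G(f)$.
Also $\Theta_G(f)>0$, because $Y(M,g)>0$.
A constant multiple of the metric given by Proposition \ref{prop-cri} has scalar curvature $f$. Smoothness follows from Lemma \ref{lemma-reg}. \qed

\subsection{Proof of Theorem \ref{thm-bdry}}
We may assume that $G$ is compact. Give the double $M'$ of $M$ the smooth structure defined by Fermi coordinates.
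Near $\pa M$, the doubled metric $g'$ has the form $dt^2+g_{|t|}$, so it is Lipschitz.
The group $G' = G \times \mathbb{Z}_2$ acts smoothly and preserves $g'$.
The only term of $R_{g'}$ which contains two derivatives in $t$ is $-2\pa_t^2\log\sqrt{\det g_{|t|}}$,
and $\pa_t\log\sqrt{\det g_{|t|}}$ jumps by $-2H_g$ at $t = 0$. Hence, for even functions $u$,
\[E_{g'}(u) = 2\left( E_g(u) + 2\int_{\pa M}H_gu^2 \right), \quad \text{and so} \quad Y_{G'}(M',g') = 2^{2/n}Y_G(M,\pa M,g).\]
The $G'$-orbit containing $O$ has $2k$ points if $O$ lies in the interior, and $k$ points if $O \subset \pa M$.
If the asserted inequality fails, then Lemma \ref{lemma-coer} and Proposition \ref{prop-main} show that $O$ is a single boundary point,
and that $M'$ has a round $G'$-invariant metric conformal to $g'$.
The reflection of $M'$ is then an isometry of $\ms^n$ whose fixed point set is the hypersurface $\pa M$. Thus $\pa M$ is an equator and $M$ is a hemisphere.

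Finally, Theorem \ref{thm-rough} (2) gives a positive minimizer on $M'$, whose restriction attains $Y_G(M,\pa M,g)$.
Every such minimizer, including the round one above, is smooth up to $\pa M$ by Cherrier's theorem \cite{Ch}.
Its Euler--Lagrange equation says that the scalar curvature is constant and the boundary is minimal. \qed

\appendix
\section{Regularity of solutions}\label{sec-reg}
The two facts below are standard. We indicate how they follow from linear theory for metrics of class $W^{1,q}$, $q>n$.

\begin{lemma}\label{lemma-reg}
Let $g \in W^{1,q}_{\rm loc}$ be a metric on a connected manifold and $f$ a bounded function.
Suppose that $u \in H^1_{\rm loc}$ satisfies $E_g(u,z) = \int f|u|^{2^*-2}uz\,dv_g$ for all test functions $z$.
Then $u \in W^{1,q}_{\rm loc}$. If $u \ge 0$, then $u>0$ or $u \equiv 0$. If in addition $g$ and $f$ are smooth, then so is $u$.
\end{lemma}
\begin{proof}
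In coordinates, the equation is
\begin{equation}\label{eq-lin}
\mathcal{A}u := -\pa_i\left( a\sqrt{\det g}\,g^{ij}\pa_ju + P^iu \right) + P^i\pa_iu + Qu = \sqrt{\det g}\,f|u|^{2^*-2}u,
\end{equation}
with $P \in L^q_{\rm loc}$ and $Q \in L^{q/2}_{\rm loc}$.
The functions $|P|^2$, $Q$ and $|u|^{2^*-2}$ belong to $L^{n/2}_{\rm loc}$, so the truncation argument of Trudinger \cite{Tr} gives $u \in L^s_{\rm loc}$ for every $s<\infty$.
The right side can then be absorbed in the term $Qu$. Local boundedness, H\"older continuity and the Harnack inequality follow from \cite{St}.

Next, $\pa_i(P^iu)$ and $Qu$ belong to $W^{-1,q}_{\rm loc}$.
If $\pa u \in L^s_{\rm loc}$ with $2 \le s<q$, then $P^i\pa_iu \in W^{-1,s'}_{\rm loc}$, where $\frac1{s'} = \max\{\frac1s+\frac1q-\frac1n,\frac1q\}$.
The $L^{s'}$-theory for equations in divergence form with continuous leading coefficients gives $\pa u \in L^{s'}_{\rm loc}$.
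After finitely many steps we reach $s' = q$. The last claim follows from Schauder theory.
\end{proof}

\begin{lemma}\label{lemma-Ric}
If $g \in W^{1,q}_{\rm loc}$ and $\Ric[g] = 0$ in the sense of distributions, then the harmonic charts are of class $W^{2,q}_{\rm loc}$ and form a smooth atlas in which $g$ is smooth.
\end{lemma}
\begin{proof}
We follow DeTurck and Kazdan \cite{DK}. As $g$ is H\"older continuous, harmonic coordinates exist near every point, and they belong to $W^{2,q}_{\rm loc}$ by the $L^q$-theory.
In these coordinates $g \in W^{1,q}_{\rm loc}$, and the equation says that $\pa_l(g^{lm}\pa_mg_{ij})$ is a quadratic expression in $\pa g$ with coefficients smooth in $g$.
So if $\pa g \in L^s_{\rm loc}$ with $s>n$, then $\pa g \in L^{s'}_{\rm loc}$ for every finite $s'$ with $\frac1{s'} \ge \frac2s-\frac1n$.
By iteration, $\pa g \in L^s_{\rm loc}$ for all $s<\infty$. Then $g \in W^{2,s}_{\rm loc}$ for all $s<\infty$, and $g$ is smooth by Schauder theory.
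Harmonic functions are then smooth in these charts, and hence so are the transition maps.
\end{proof}

\end{document}
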